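\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\Leb}{\mathcal L}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\spn}{span}

\title[The restricted Besicovitch--Federer theorem]{The Besicovitch--Federer theorem for restricted families of projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

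\begin{abstract}
Let $\gamma$ be a nondegenerate curve in $\R^n$ and let $1\le k<n$. We prove that a purely $k$-unrectifiable set of $\sigma$-finite $\HH^k$ measure has null projection onto almost every $k$-dimensional osculating space of $\gamma$. Thus a single curve in the Grassmannian detects unrectifiability. The case $n=3$ answers a question of Harris. The theorem extends to nonlinear families and to general measures. It characterizes the null unions of $SL_2$ lines, and of circles, at the critical dimension. The main tool is a stable product rule for CR functions on jet groups.
\end{abstract}

\maketitle

\section{Introduction}

A set $E\subset\R^n$ is \emph{purely $k$-unrectifiable} if it meets every Lipschitz image of $\R^k$ in an $\HH^k$-null set. Besicovitch \cite{B} and Federer \cite{F} proved that a measurable set with $\HH^k(E)<\infty$ is purely $k$-unrectifiable if and only if its projection onto almost every $k$-plane is null.

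The theory of restricted projections replaces the Grassmannian by a curve in it. Call $\gamma\in C^{n-1}(I,\R^n)$ \emph{nondegenerate} if $\det(\gamma,\gamma',\dots,\gamma^{(n-1)})$ does not vanish on the compact interval $I$. Let $\pr_t$ be the orthogonal projection onto $\spn(\gamma(t),\dots,\gamma^{(k-1)}(t))$.

\subsection*{Previous results}
For Borel sets $E$ and almost every $t$, one has $\dim\pr_tE=\min(k,\dim E)$. In $\R^3$ this was conjectured by F\"assler and Orponen \cite{FO} and proved in \cite{KOV,PYZ,GGM,G6}. Gan, Guo and Wang \cite{GGW} proved it for smooth curves in all dimensions. If $\dim E>k$, then $\HH^k(\pr_tE)>0$ for almost every $t$. This was proved in \cite{G6,H1} for $n=3$, and by Jeon and Oh \cite{JO} for smooth curves in general.

These results leave open the critical case of sets of finite $\HH^k$ measure. There the known $L^p$ estimates lose a factor $\delta^{-\eps}$ at scale $\delta$, and they do not distinguish rectifiable from unrectifiable sets. The same is true of the $SL_2$ Kakeya inequality of Harris \cite{H2} and of the recently announced Kakeya maximal estimate in $\R^3$ \cite{OAI}. Harris \cite[Section 6, Problem 4]{H2} asked whether there is a restricted Besicovitch--Federer theorem in $\R^3$.

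The closest results that we know of are these. Hovila, E.~J\"arvenp\"a\"a, M.~J\"arvenp\"a\"a and Ledrappier \cite{HJJL} proved the theorem for transversal families, but the families $\pr_t$ are not transversal when $n\ge3$. Tasso \cite{T} proved a version for measures, which needs a set of planes of positive measure in the Grassmannian. Results on special families of circles are recalled below.

\subsection*{New results}

\begin{theorem}\label{main}
Let $1\le k<n$, let $\gamma$ be nondegenerate, and let $E\subset\R^n$ be $\HH^k$-measurable with $\sigma$-finite $\HH^k$ measure.
\begin{enumerate}
\item[(a)] If $E$ is purely $k$-unrectifiable, then $\HH^k(\pr_tE)=0$ for almost every $t\in I$.
\item[(b)] Otherwise $\HH^k(\pr_tE)>0$ for all but finitely many $t\in I$.
\end{enumerate}
\end{theorem}

Part (b) is elementary. To our knowledge, no case of (a) with $n\ge3$ was known. Averaging (a) over rotations of $\gamma$ recovers the classical theorem, which our proof does not use. The next corollary answers Harris's question, both for lines and for planes.

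\begin{corollary}\label{three}
Let $\gamma:I\to S^2$ be $C^2$ with $\det(\gamma,\gamma',\gamma'')\ne0$, and let $E\subset\R^3$ be Borel. If $\HH^1(E)<\infty$, then $E$ is purely $1$-unrectifiable if and only if its projection onto $\spn\gamma(t)$ has zero length for a.e.\ $t$. If $\HH^2(E)<\infty$, then $E$ is purely $2$-unrectifiable if and only if its projection onto $\gamma(t)^\perp$ has zero area for a.e.\ $t$.
\end{corollary}

We prove a more general statement. Let $1\le k<N$ and let $Z\subset\R^n$ be compact. Consider real functions $f_z\in C^{N-1}(I)$, $z\in Z$. Assume that for a constant $C_0$ and a modulus of continuity $\omega$, every difference $f=f_z-f_{z'}$ satisfies
\begin{equation}\label{nd}
\begin{gathered}
C_0^{-1}|z-z'|\le\max_{i<N}|f^{(i)}(t)|\le C_0|z-z'|,\\
|f^{(N-1)}(t)-f^{(N-1)}(s)|\le\omega(|t-s|)\,|z-z'|
\end{gathered}
\end{equation}
for all $s,t\in I$. For $N=3$ this is essentially the cinematic condition of \cite{PYZ}. Put
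\[
\Pi_tz=\big(f_z(t),f_z'(t),\dots,f_z^{(k-1)}(t)\big)\in\R^k .
\]

\begin{theorem}\label{general}
Assume \eqref{nd}.
\begin{enumerate}
\item[(a)] Let $\mu$ be a finite Borel measure on $Z$ that vanishes on every Lipschitz image of $\R^k$. Let $\mu_{t,x}$ be its conditional measures on the fibres $\Pi_t^{-1}(x)$. Then for a.e.\ $t$, the measure $\mu_{t,x}$ has no atoms for almost every $x$ with respect to the absolutely continuous part of $\Pi_{t\#}\mu$.
\item[(b)] If $E\subset Z$ is $\HH^k$-measurable, purely $k$-unrectifiable and of $\sigma$-finite $\HH^k$ measure, then $\Pi_tE$ is Lebesgue null for a.e.\ $t$.
\end{enumerate}
\end{theorem}

Part (a) makes no assumption on the dimension of $\mu$. It is a restricted counterpart of Tasso's rectifiability criterion \cite{T}.

As in \cite{H2}, write $\ell(a,b,c)=\{(as+b,s,c+bs/2):s\in\R\}$. These are horizontal lines of the Heisenberg group, that is, $SL_2$ lines up to a linear map.

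\begin{corollary}\label{unions}
\begin{enumerate}
\item[(a)] Let $E\subset\R^3$ be Borel with $\sigma$-finite $\HH^2$ measure. Then $\bigcup_{z\in E}\ell(z)$ has zero volume if and only if $E$ is purely $2$-unrectifiable.
\item[(b)] Let $E\subset\R^2\times(0,\infty)$ be Borel with $\sigma$-finite $\HH^1$ measure. The union of the circles with centre $x$ and radius $r$, $(x,r)\in E$, has zero area if and only if $E$ is purely $1$-unrectifiable.
\end{enumerate}
\end{corollary}

Harris \cite{H2} built null $SL_2$ Besicovitch sets from one particular product set $E$. Part (b) is the endpoint of Wolff's theorem \cite{W} that the union has positive area when $\dim E>1$. The zero-area statement was known for constant radius \cite{ST}, and for self-similar sets of centres with slowly varying radius \cite{LMT}.

The analogue of (a) for arbitrary lines in $\R^3$ is false. Let $\mathcal C$ be a copy of the four-corner Cantor set whose first coordinate projection is an interval. The lines $\{(x_1+tv,x_2,t):t\in\R\}$ with $x_1\in[0,1]$ and $(x_2,v)\in\mathcal C$ fill a set of positive volume, although $[0,1]\times\mathcal C$ is purely $2$-unrectifiable with finite $\HH^2$ measure.

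\subsection*{The idea of the proof}
Regard $z$ as a particle with position $\Pi_tz$ and velocity $f_z^{(k)}(t)$. If the conclusion of Theorem \ref{general}(a) fails, then near some point of spacetime the particles have almost constant density, and almost a single velocity $u(t,x)$ at each point. Ignoring errors and acceleration, this gives
\[
Y\beta(u)+V(u\beta(u))=0\quad\text{for every }\beta,
\]
where $Y=\partial_t+\sum_{i\le k-2}x_{i+1}\partial_{x_i}$ and $V=\partial_{x_{k-1}}$. Put $L=Y+iV$ and $m=(u-i)^{-1}$. The choices $\beta(v)=(v-i)^{-1}$ and $\beta(v)=(v-i)^{-2}$ give
\[
Lm=0,\qquad L(m^2)+Vm=0 .
\]
Bounded solutions of $Lm=0$ (CR functions) form an algebra. So $Vm=0$, hence $Ym=0$, and $u$ is constant.

Section 2 shows that this argument is stable under errors that are small only in a weak, scale-invariant sense. Sections 3 and 4 deal with acceleration and show that flatness passes from one scale to the next. Section 5 iterates this to find a Lipschitz image of positive measure.

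Several ingredients adapt known ideas. The equations for $\beta(u)$ are in the spirit of kinetic formulations \cite{LPT}. The extension in Section 2 imitates the holomorphic extension of CR functions on tubes \cite{BT}. We use it as extensions are used to estimate Jacobians in \cite{BN}. We also use a form of Murat's lemma \cite{Mu}, Lipschitz truncation \cite{AF}, and an iteration of De Giorgi type.

\subsection*{Notation}
On $\R^k$ we use coordinates $x=(x_0,\dots,x_{k-1})$ and the maximum norm. Put $\square_r=(-r,r)^k$ and $\Omega_s=(-s,s)\times\square_s$. Lebesgue measure is written $|\cdot|$ or $\Leb$. The \emph{graph measure} of a function $u$ is the image of Lebesgue measure under $p\mapsto(p,u(p))$. In Sections 2 and 4, constants depend only on $k$ and $N$.

\section{Approximate CR functions on the jet group}

Let $Sx=(x_1,\dots,x_{k-1},0)$, $\e=(0,\dots,0,1)$ and $D_\sigma=\operatorname{diag}(\sigma^k,\dots,\sigma)$. Then
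\begin{equation}\label{comm}
e^{\sigma sS}D_\sigma=D_\sigma e^{sS},\qquad D_\sigma\e=\sigma\e .
\end{equation}
Give $\R\times\R^k$ the group law $(t,x)(s,x')=(t+s,e^{sS}x+x')$ and the dilations $\delta_\sigma(t,x)=(\sigma t,D_\sigma x)$. This is a stratified group, generated by the left-invariant fields $Y$ and $V$ above. The field $\partial_{x_i}$ is a commutator of length $k-i$ in $Y$ and $V$.

Write $\nabla=(Y,V)$, $\dv(g_1,g_2)=Yg_1+Vg_2$ and $L=Y+iV$. Balls $B(p,r)$ are taken in the Carnot--Carath\'eodory metric $d$, and $B_r=B(0,r)$. Their volume is $cr^Q$, where $Q=1+k(k+1)/2$.

For a Schwartz function $K$, possibly vector valued, put
\[
K_\sigma f(p)=\int f(p\,\delta_\sigma q)K(q)\,dq .
\]
We use the following standard facts; see \cite[Chapter 1]{FS} and \cite[Sections 3 and 11]{HK} for background. In (K1)--(K3), each constant and each Schwartz seminorm of a new kernel is controlled by finitely many seminorms of $K$.
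\begin{enumerate}
\item[(K1)] If $W$ is a product of $l\ge1$ of the fields $Y,V$, then each of $\sigma^lWK_\sigma$, $\sigma^lK_\sigma W$ and $\sigma\partial_\sigma K_\sigma$ has the form $K'_\sigma$ with $\int K'=0$.
\item[(K2)] If $\int K=0$, then $K_\sigma=\sigma K'_\sigma\cdot\nabla=\sigma\dv K''_\sigma$ for Schwartz kernels $K',K''$. If $K$ is supported in a coordinate cube, so are $K'$ and $K''$.
\item[(K3)] If $\int K=0$, then $\int_0^\infty\|K_\sigma f\|_2^2\,\frac{d\sigma}\sigma\lesssim\|f\|_2^2$, and $\|\int_a^bK_\sigma f\,\frac{d\sigma}\sigma\|_2\lesssim\|f\|_2$ uniformly in $a,b$.
\item[(K4)] Smooth functions satisfy $|\varphi(p)-\varphi(q)|\lesssim d(p,q)(\mathcal M|\nabla\varphi|(p)+\mathcal M|\nabla\varphi|(q))$, where $\mathcal M$ is the maximal operator. A function has a locally $d$-Lipschitz representative if and only if its distributional gradient $\nabla$ is locally bounded.
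\end{enumerate}
To get (K2), write $K$ as a Euclidean divergence and express the coordinate derivatives through commutators. Fact (K3) follows from (K1), (K2) and the Cotlar--Stein lemma.

For a distribution $T$ on a ball $B$, set
\[
\|T\|_{*,B}=\sup\{|\langle T,\varphi\rangle|:\varphi\in C_c^\infty(B),\ \|\nabla\varphi\|_\infty\le1\}.
\]

\begin{lemma}\label{murat}
Let $1\le r\le7$ and $0<\eps\le1$. Suppose that $T=\dv b$ on $B_{r+1}$, with $|b|\lesssim1$, and that $\|T\|_{*,B_{r+1}}\lesssim\eps$. Then $T=\dv g$ on $B_r$, with $\|g\|_2\lesssim\eps^{1/2}$.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(B_r)$ be real with $\|\nabla\varphi\|_2=1$, and let $O=\{\mathcal M|\nabla\varphi|>\lambda\}$. Then $|O|\lesssim\lambda^{-2}$, and $O\subset B_{r+1/2}$ if $\lambda$ exceeds a constant. By (K4), the restriction of $\varphi$ to the complement of $O$ has a $C\lambda$-Lipschitz extension $\varphi_\lambda$. This extension has compact support in $B_{r+1}$, and $\nabla\varphi_\lambda=\nabla\varphi$ a.e.\ outside $O$. Mollifying $\varphi_\lambda$, we get
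\[
|\langle T,\varphi\rangle|\lesssim\eps\lambda+\int_O(|\nabla\varphi|+\lambda)\lesssim\eps\lambda+\lambda^{-1}.
\]
Take $\lambda=C\eps^{-1/2}$ and apply the Hahn--Banach theorem.
\end{proof}

\begin{proposition}[Stable product rule]\label{product}
There is $c>0$ such that, if $|m|\le1$ on $B_8$ and $\|Lm\|_{*,B_8}\le\eps$, then $\|L(m^2)\|_{*,B_3}\lesssim\eps^c$.
\end{proposition}

\begin{proof}
We may assume that $\eps$ is small. Let $a$ be the product of $m$ and a smooth cutoff that is supported in $B_7$ and equals $1$ on $B_6$. By Lemma \ref{murat},
\begin{equation}\label{La}
La=\dv g+h,\qquad\|g\|_2\lesssim\eps^{1/2},\quad\|h\|_2\lesssim1,\quad h=0\text{ on }B_6 .
\end{equation}
We extend $a$ to a smooth function $M(\sigma,t,x)$, $\sigma>0$, that is almost annihilated by two commuting vector fields. The ordinary product rule can then be applied to $M$.

\step{Step 1: symbols.}
Use the volume-preserving coordinates $(t,y)$, where $y=e^{-tS}x$. In them $Y=\partial_t$. Let $\hat f(t,\zeta)$ be the Fourier transform in $y$, and put $\xi=D_\sigma(e^{-tS})^T\zeta$. By \eqref{comm},
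\[
\widehat{K_\sigma f}(t,\zeta)=\int\kappa(s,\xi)\hat f(t+\sigma s,\zeta)\,ds,
\qquad\kappa(s,\xi)=\int K(s,x)e^{i\xi\cdot e^{-sS}x}\,dx .
\]
We call $\kappa$ the symbol of $K$. The map $K\mapsto\kappa$ is an isomorphism of Schwartz space, and $\int K=\int\kappa(s,0)\,ds$. The operator $\sigma^{k-l}\partial_{x_l}K_\sigma$ has symbol $i\xi_l\kappa$.

Write $\partial_0=\partial_t$ and $\partial_1=\partial_\sigma$. Then $\partial_j\xi=\sigma^{-1}A_j\xi$, with the constant matrices $A_0=-S^T$ and $A_1=\operatorname{diag}(k,\dots,1)$.

\step{Step 2: two vector fields.}
Fix an even function $0\le\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$. In the coordinates $(\sigma,t,x)$ define
\[
V_r=\sum_{l=0}^{k-1}\frac{(-r)^l}{l!}\partial_{x_{k-1-l}},\qquad
L_0=Y+i\!\int\!\chi(s)V_{\sigma s}\,ds,\qquad L_1=\partial_\sigma+i\!\int\! s\chi(s)V_{\sigma s}\,ds .
\]
Let $b(t)=\int_0^te^{-rS}\e\,dr$, $\Theta(t)=\zeta\cdot b(t)$ and $\bar\Theta(t,\sigma)=\int\chi(s)\Theta(t+\sigma s)\,ds$. In the $y$ coordinates, $V_r$ is differentiation along $b'(t+r)$. So, on the Fourier side,
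\[
L=e^{\Theta}\partial_te^{-\Theta},\qquad L_j=e^{\bar\Theta}\partial_je^{-\bar\Theta}\quad(j=0,1).
\]
In particular $L_0$ and $L_1$ commute. Both are divergence free.

By \eqref{comm},
\[
\Theta(t+\sigma s)-\bar\Theta(t,\sigma)=P(s,\xi):=\xi\cdot\Big(b(s)-\int\chi b\Big).
\]
For $\xi\ne0$, this is a nonconstant polynomial in $s$ with $\int\chi P\,ds=0$. By compactness, $P\ge c|\xi|$ on a set of $\chi\,ds$-measure at least $c$. Hence
\[
\mathcal Z(\xi):=\int\chi(s)e^{P(s,\xi)}\,ds\ge ce^{c|\xi|}.
\]
Also $|\partial^\alpha\mathcal Z|\lesssim_\alpha\mathcal Z$. So every derivative of $1/\mathcal Z$ is $O(e^{-c|\xi|})$.

\step{Step 3: the extension.}
Put $w=\chi e^P/\mathcal Z$, so that $\int w(s,\xi)\,ds=1$ for all $\xi$. The functions
\[
w_j(s,\xi)=\int_{-\infty}^s(A_j\xi)\cdot\partial_\xi w(r,\xi)\,dr
\]
are therefore supported in $|s|\le1$. For $f\in C_c^\infty$ write $\hat f=e^\Theta\phi$, so that $\widehat{Lf}=e^\Theta\phi'$. Consider
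\[
J=\int\frac{\chi(s)}{\mathcal Z(\xi)}\hat f(t+\sigma s)\,ds=e^{\bar\Theta}\int w(s,\xi)\phi(t+\sigma s)\,ds .
\]
Since $\partial_jw=\sigma^{-1}\partial_sw_j$, an integration by parts gives
\[
L_jJ=e^{\bar\Theta}\int(s^jw-w_j)\phi'(t+\sigma s)\,ds=\int\kappa_j(s,\xi)\widehat{Lf}(t+\sigma s)\,ds,
\]
where $\kappa_j=(s^jw-w_j)e^{-P}$. Note that $\int\kappa_1(s,0)\,ds=\int s\chi=0$. Every derivative of $\kappa_j$ is $O(e^{C|\xi|})$, with $C$ independent of the order.

Because of this growth we truncate. Let $\Lambda\ge1$, and let $\vartheta$ be a smooth cutoff that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Define $M=K_\sigma a$, where $K$ has symbol $\vartheta(\xi/\Lambda)\chi(s)/\mathcal Z(\xi)$. The Schwartz seminorms of $K$ are bounded uniformly in $\Lambda$, and $\int K=1$. Thus $|M|\lesssim1$, and $M\to a$ in $L^2$ as $\sigma\to0$. The computation above, extended from $C_c^\infty$ to $L^2$ by density, gives
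\begin{equation}\label{LM}
L_jM=K^j_\sigma La+\sigma^{-1}E^j_\sigma a\qquad(j=0,1).
\end{equation}
Here $K^j$ has symbol $\vartheta(\xi/\Lambda)\kappa_j$, and $E^j$ has symbol $\chi\mathcal Z^{-1}(A_j\xi)\cdot\partial_\xi[\vartheta(\xi/\Lambda)]$. There are fixed $C_1,c_1>0$ such that every Schwartz seminorm of $K^j$ is $O(e^{C_1\Lambda})$ and every Schwartz seminorm of $E^j$ is $O(e^{-c_1\Lambda})$.

For $j=1$ there is extra cancellation. Since $\int K^1=0$, (K2) gives $K^1_\sigma=\sigma\dv K'_\sigma$. The symbol of $E^1$ vanishes for $|\xi|\le1$. Dividing it by $\sum\xi_l^2$ shows that $E^1_\sigma=\sum_l(\sigma^{k-l}\partial_{x_l})^2E''_\sigma$. By (K1), this equals $\sigma\dv E'_\sigma$ with $\int E'=0$. Hence
\begin{equation}\label{LM1}
L_1M=\dv F,\qquad F=\sigma K'_\sigma La+E'_\sigma a,
\end{equation}
where $K'$ and $E'$ obey the same seminorm bounds as $K^1$ and $E^1$.

\step{Step 4: square function bounds.}
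Choose $\Lambda$ by $e^{(C_1+c_1)\Lambda}=\eps^{-1/2}$. Put $\sigma_0=e^{-c_1\Lambda/2}$, which is a fixed positive power of $\eps$. Define
\[
\tn{G}^2=\|G(\sigma_0,\cdot)\|_{L^2(B_4)}^2+\int_0^{\sigma_0}\|G(\sigma,\cdot)\|_{L^2(B_4)}^2\,\frac{d\sigma}\sigma .
\]
Insert \eqref{La} in \eqref{LM} and \eqref{LM1}. Use (K1) and (K3) for the terms containing $g$ or $a$, and the rapid decay of the kernels for the terms containing $h$. For any fixed $l$ we obtain
\[
\tn{\sigma L_0M}+\tn F\lesssim_le^{C_1\Lambda}(\eps^{1/2}+\sigma_0^l)+e^{-c_1\Lambda}.
\]
Taking $l$ large, and applying (K1) and (K3) to $M$ itself, we get
\begin{equation}\label{sq1}
\tn{\sigma L_0M}+\tn F\lesssim\sigma_0^2,\qquad\tn{\sigma\nabla M}\lesssim1 .
\end{equation}

Let $\varphi\in C_c^\infty(B_3)$ with $|\nabla\varphi|\le1$. Fix a smooth kernel $H$ of integral $1$ that is even in each coordinate and supported in a coordinate cube inside $B_1$. Put $\Phi=H_\sigma\varphi$. For $\sigma\le1$ it is bounded and supported in $B_4$.

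By (K1) and (K2), $L_jH_\sigma=H^j_\sigma\cdot\nabla$ for compactly supported kernels $H^j$. The functions $t$ and $x_{k-1}$ are fixed by $H_\sigma$ and annihilated by $L_1$. Their gradients are $(1,0)$ and $(0,1)$, so $\int H^1=0$. Therefore
\begin{equation}\label{sq2}
\|L_0\Phi\|_\infty+\tn{\sigma\nabla L_0\Phi}+\tn{L_1\Phi}\lesssim1 .
\end{equation}

\step{Step 5: Stokes' formula.}
Let $\mathcal I(\sigma)=\int L_0(M^2)\Phi\,dp=-\int M^2L_0\Phi\,dp$. As $\sigma\to0$, this tends to $\langle L(m^2),\varphi\rangle$. By \eqref{sq1}, $|\mathcal I(\sigma_0)|\lesssim\sigma_0$. Since $L_0$ and $L_1$ commute and are divergence free,
\begin{align*}
\mathcal I'(\sigma)&=\int\big(L_0(M^2)L_1\Phi-L_1(M^2)L_0\Phi\big)\,dp\\
&=2\int M\,L_0M\,L_1\Phi\,dp+2\int F\cdot\nabla(ML_0\Phi)\,dp .
\end{align*}
By Cauchy--Schwarz, \eqref{sq1} and \eqref{sq2},
\[
\int_0^{\sigma_0}|\mathcal I'|\,d\sigma\lesssim\tn{\sigma L_0M}\,\tn{L_1\Phi}+\tn F\big(\tn{\sigma\nabla M}+\tn{\sigma\nabla L_0\Phi}\big)\lesssim\sigma_0^2 .
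\]
Hence $|\langle L(m^2),\varphi\rangle|\lesssim\sigma_0$.
\end{proof}

For a ball $B$, let $m_B$ be the mean of $m$ on $B$, and put
\[
\osc(m,B)=\frac1{|B|}\int_B|m-m_B|,\qquad
\err(m,B)=\frac{\|Lm\|_{*,8B}+\|L(m^2)+Vm\|_{*,8B}}{|B|}.
\]

\begin{corollary}\label{rigid}
There is $c_0\in(0,1)$ such that $\osc(m,B)\lesssim\err(m,B)^{c_0}$ whenever $|m|\le1$ on $8B$.
\end{corollary}

\begin{proof}
Both sides are invariant under left translations and dilations. So let $B=B_1$, and assume that $\eps=\err(m,B)\le1$. By Proposition \ref{product}, $\|Vm\|_{*,B_3}\lesssim\eps^c$. The same then holds for $Ym=Lm-iVm$. By Lemma \ref{murat}, $\nabla m=\dv g$ on $B_2$, for a matrix field $g$ with $\|g\|_2\lesssim\eps^{c/2}$.

Take $H$ as above. By (K1) and (K2), the operators $\partial_\sigma H_\sigma$ and $\nabla H_\sigma$ have the form $K_\sigma\cdot\nabla$, with $K$ supported in $B_1$. So on $B_1$, for $\sigma\le1$, both $\partial_\sigma H_\sigma m$ and $\nabla H_\sigma m$ have the form $\sigma^{-1}K'_\sigma g$ with $\int K'=0$. Integrating the first in $\sigma$ and using (K3) gives $\|H_1m-m\|_{L^2(B_1)}\lesssim\|g\|_2$. The second gives $|\nabla H_1m|\lesssim\|g\|_2$ on $B_1$. Together these prove the claim.
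\end{proof}

\section{A Liouville theorem}

For a function $g$ of one variable, put
\[
\pi_tg=(g(t),\dots,g^{(k-1)}(t)),\qquad c_g(t)=(t,\pi_tg).
\]
For smooth $\varphi$,
\begin{equation}\label{chain}
\tfrac d{dt}\varphi(c_g(t))=\big(Y\varphi+g^{(k)}(t)V\varphi\big)(c_g(t)).
\end{equation}
For $x\in\R^k$, let $T_x(t)=\sum_{i<k}x_it^i/i!$.

We need one fact about Wronskians. If $f_i=t^{d_i}$ with $0\le d_1<\dots<d_k$, then by Vandermonde's formula
\begin{equation}\label{wr}
\det(f_i^{(j-1)})_{i,j=1}^k=c\,t^{\sum_i(d_i-i+1)},\qquad c\ne0 .
\end{equation}
A space of polynomials has a basis with distinct degrees. Looking at leading terms, we see that $k$ polynomials with a nonzero constant Wronskian all have degree less than $k$.

\begin{lemma}\label{liouville}
Let $\nu$ be a finite, compactly supported measure on the polynomials of degree less than $N$, and let $u\in L^\infty(\Omega_s)$. Suppose that the image of $\nu\times dt$ under $(g,t)\mapsto(c_g(t),g^{(k)}(t))$ agrees on $\Omega_s\times\R$ with the graph measure of $u$. Then there is $g_*\in\supp\nu$, with $\pi_0g_*=0$, such that the restriction of $\nu$ to $\{\pi_0g\in\square_s\}$ is the image of $\Leb|_{\square_s}$ under $x\mapsto g_*+T_x$.
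\end{lemma}

\begin{proof}
Constants here may depend on $\nu$ and $s$.

\step{Step 1: the position determines the polynomial.}
We show by induction on $l\ge k$ that there is $u_l\in L^\infty(\Omega_s)$ with
\begin{equation}\label{ul}
V^{l-k+1}u_l=0,\qquad g^{(l)}(t)=u_l(c_g(t))\quad\text{for a.e.\ $(g,t)$ with }c_g(t)\in\Omega_s .
\end{equation}
Integrating \eqref{chain} against $\nu\times dt$ gives $\int(Y\varphi+uV\varphi)=0$ for $\varphi\in C_c^\infty(\Omega_s)$. So $Vu=0$, and we take $u_k=u$.

Assume \eqref{ul}. Then $u_l$ is bounded and is a polynomial of degree at most $l-k$ in $x_{k-1}$. Hence $Vu_l$ is bounded. Multiply \eqref{chain} by $g^{(l)}(t)$ and integrate by parts in $t$. This gives $|\int(Y\varphi+uV\varphi)u_l|\lesssim\|\varphi\|_1$. As $u$ does not depend on $x_{k-1}$, it follows that $u_{l+1}:=Yu_l+uVu_l$ is bounded. So $\nabla u_l$ is bounded, and we may take $u_l$ locally $d$-Lipschitz.

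Mollify $u_l$ by averaging left translates; this commutes with $Y$ and $V$. Apply \eqref{chain} to the mollified functions and pass to the limit, using that $\nu\times dt$ projects to Lebesgue measure on $\Omega_s$. We get $g^{(l+1)}(t)=u_{l+1}(c_g(t))$ almost everywhere. Finally, $[V,Y]$ commutes with $V$, so $V^{l-k+2}u_{l+1}=0$. This completes the induction.

For $p=(t,x)\in\Omega_s$, let $G(p)$ be the polynomial of degree less than $N$ whose derivatives at $t$ are $x,u_k(p),\dots,u_{N-1}(p)$. The map $G$ is continuous, and Lipschitz in $x_{k-1}$. By \eqref{ul} and continuity,
\begin{equation}\label{G}
G(\Omega_s)\subset\supp\nu,\qquad G(c_g(t))=g\quad\text{whenever }g\in\supp\nu,\ c_g(t)\in\Omega_s .
\end{equation}

\step{Step 2: $G(0,\cdot)$ is locally Lipschitz in the Euclidean metric.}
Work near a fixed point of $\square_s$, and let $\sigma>0$ be small. Given $g=G(0,x)$, $\tau\in[0,1]$ and a small number $r$, put $g'=G(\sigma\tau,\pi_{\sigma\tau}g+r\e)$. By \eqref{G}, $\|g'-g\|\lesssim|r|$ in any fixed norm, and $g'=G(0,\pi_0g')$. Since $\pi_{\sigma\tau}(g'-g)=r\e$, Taylor's formula and \eqref{comm} give
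\[
\sigma D_\sigma^{-1}(\pi_0g'-x)=r\big(e^{-\tau S}\e+O(\sigma)\big).
\]
The vectors $e^{-\tau S}\e$ with $\tau=0,\frac1k,\dots,\frac{k-1}k$ form a basis of $\R^k$. Fix $\sigma$ small enough, and write $|x|_\sigma=|\sigma D_\sigma^{-1}x|$. If $x'$ is close to $x$, then $k$ such moves reduce the $|\cdot|_\sigma$-distance to $x'$ by at least half. They change the polynomial by $O(|x-x'|_\sigma)$. Iterating and using continuity, we get $\|G(0,x)-G(0,x')\|\lesssim|x-x'|_\sigma$.

\step{Step 3: the Wronskian.}
We have $\pi_{t\#}\nu=\Leb$ on $\square_s$ for a.e.\ $|t|<s$, hence for all $|t|<s$ by continuity. Restrict $x$ to a cube compactly contained in $\square_s$, and let $t$ be small. By \eqref{G}, the Lipschitz map $x\mapsto\pi_tG(0,x)$ is injective and preserves Lebesgue measure. So its Jacobian is $\pm1$ almost everywhere.

This Jacobian is the Wronskian, at $t$, of the polynomials $\partial_{x_i}G(0,x)$. Using rational $t$, we see that for a.e.\ $x$ the Wronskian is a nonzero constant. These polynomials therefore have degree less than $k$. Hence $G(0,x)-T_x$ does not depend on $x$. Take $g_*=G(0,0)$ and use \eqref{G}.
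\end{proof}

\section{Flatness passes to smaller scales}

Let $X=C^{N-1}[-1,1]$, with the norm $\|g\|=\max_{i<N}\sup|g^{(i)}|$. Call $g\in X$ an \emph{$\eps$-polynomial} if $\max g^{(N-1)}-\min g^{(N-1)}\le\eps\|g\|$.

Let $g$ be an $\eps$-polynomial, and let $t_1$ lie in an interval $J\subset[-1,1]$ of length $\ell$. Put $v=g^{(k)}$ and $R=\sup_J|v|$. Let $\tilde v$ be the Taylor polynomial of $v$ at $t_1$ of degree $N-1-k$. For small $\eps$, Taylor's formula gives $\|g\|\lesssim\max_{i<N}|g^{(i)}(t_1)|$ and $\sup_J|v-\tilde v|\le\eps\|g\|\ell^{N-1-k}$. Markov's inequality then gives $\|g\|\lesssim|\pi_{t_1}g|+\ell^{-(N-1-k)}\sup_J|\tilde v|$. Absorbing the error term, we get
\begin{equation}\label{poly}
\|g\|\lesssim|\pi_{t_1}g|+\ell^{-N}R,\qquad\sup_J|v-\tilde v|\lesssim\eps(|\pi_{t_1}g|+R).
\end{equation}

Let $\mu$ be a finite Borel measure on $X$, and let $u$ be a real Borel function on $(-1,1)\times\R^k$. The \emph{defect} of $(\mu,u)$ at time $t$ is the measure
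\[
\Delta_t=|\pi_{t\#}\mu-\Leb|+\pi_{t\#}\big(\mu|_{\{g\,:\,g^{(k)}(t)\ne u(c_g(t))\}}\big)
\]
on $\R^k$. We make two definitions.
\begin{itemize}
\item The pair $(\mu,u)$ is an \emph{$\eps$-tiling} if $\mu$-a.e.\ $g$ is an $\eps$-polynomial, and $\Delta_t(\square_1)\le\eps$ for all $t\in(-1,1)$ outside a set of measure at most $\eps$.
\item The measure $\mu$ is \emph{$\eta$-flat} if $\mu\{g:|\pi_0g|<\frac12,\ \sup|g^{(k)}|\le\eta\}\ge1-\eta$.
\end{itemize}
No bound on $\|g\|$ is assumed. The main task in the next proof is to rule out very fast particles.

\begin{proposition}\label{gap}
There is $\eta=\eta(k,N)\in(0,\frac1{10})$ with the following property. Let $(\mu_j,u_j)$ be $\eta$-flat $\eps_j$-tilings, with $\eps_j\to0$. Along a subsequence, there are measures $\nu_j\le\mu_j$ that converge weakly to a measure $\nu$ on $X$. The restriction of $\nu$ to $\{\pi_0g\in\square_{1/30}\}$ is the image of $\Leb|_{\square_{1/30}}$ under $x\mapsto g_*+T_x$, where $\pi_0g_*=0$ and $\|g_*\|\lesssim1$.
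\end{proposition}

\begin{proof}
\step{Step 1: removing the bad times.}
Let $W_j=\{t:\Delta_t(\square_1)>\eps_j\}$ be the set of bad times for $(\mu_j,u_j)$. An \emph{arc} of $g$ is a component $J$ of $\{t:c_g(t)\in\Omega_1\}$. Discard the arc if $|J\cap W_j|>\eps_j^{1/2}|J|$. Let $F_j$ be the restriction of $\mu_j\times dt$ to the pairs $(g,t)$ such that $t$ lies in a retained arc of $g$.

By the maximal inequality, all discarded arcs lie in one set of times of measure $O(\eps_j^{1/2})$. Their mass at good times is therefore $o(1)$. The mass of $F_j$ at good times is $O(1)$. By the rule for discarding, its mass at bad times is $O(\eps_j^{1/2})$. Hence
\begin{equation}\label{tv}
\parbox{0.8\textwidth}{the image of $F_j$ under $(g,t)\mapsto(c_g(t),g^{(k)}(t))$ is within $o(1)$, in total variation, of the graph measure of $u_j$ on $\Omega_1$.}
\end{equation}

\step{Step 2: the approximate equations.}
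Put $m_j=(u_j-i)^{-1}$ and $\alpha=1/(3N)$. Fix $0<h<s\le\frac12$ and $0<\rho\le1$. We claim that
\begin{equation}\label{eqs}
|\langle Lm_j,\varphi\rangle|+|\langle L(m_j^2)+Vm_j,\varphi\rangle|\lesssim h^{-1}\big(\|\varphi\|_1+\rho^\alpha|\Omega_s\cap\{|u_j|>4\}|\big)+o(1),
\end{equation}
uniformly over $\varphi\in C_c^\infty(\Omega_{s-h})$ with $|\nabla\varphi|\le1$ and $|\varphi|\le16\rho$.

Let $\beta(v)$ be $(v-i)^{-1}$ or $(v-i)^{-2}$. Since $Y+vV=L+(v-i)V$, the two pairings in \eqref{eqs} equal $-\int(Y\varphi+u_jV\varphi)\beta(u_j)$. The function $(1+|v|)\beta(v)$ is bounded. So, by \eqref{tv} and \eqref{chain}, it suffices to estimate $\int\psi'\beta(v)\,dF_j$, where $\psi=\varphi\circ c_g$ and $v=g^{(k)}$.

An \emph{$s$-arc} of $g$ is a component $J$ of $\{t:c_g(t)\in\Omega_s\}$ that lies in a retained arc. Define $\ell$, $R$ and $\tilde v$ for $J$ as in \eqref{poly}. On $J$ we have $|v-\tilde v|\lesssim\eps_j(1+R)$ and $|\tilde v'|\lesssim(1+R)/\ell$. If $R\ge1$, the sublevel set estimate for polynomials gives
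\begin{equation}\label{remez}
|\{t\in J:|v(t)|\le\kappa R\}|\lesssim(\kappa+\eps_j)^{1/N}\ell\qquad(\kappa>0).
\end{equation}
Call $J$ \emph{fast} if $R>R_0$, and \emph{slow} otherwise. By \eqref{remez}, we can choose the constant $R_0$ so that, for large $j$, $|v|>4$ on at least half of every fast $s$-arc. By \eqref{tv},
\begin{equation}\label{fast}
F_j(\text{fast $s$-arcs})\le2|\Omega_s\cap\{|u_j|>4\}|+o(1).
\end{equation}

The curve $c_g|_J$ has its endpoints on $\partial\Omega_s$, and its speed in the maximum norm is at most $1+R$. So $\psi$ vanishes at the endpoints of $J$. If $\psi$ is not identically zero on $J$, then $\ell(1+R)\ge h$. We consider only such $J$.

On a slow $s$-arc, replace $\beta(v)$ by $\beta(\tilde v)$ and integrate by parts. This gives
\[
\Big|\int_J\psi'\beta(v)\,dt\Big|\lesssim h^{-1}\int_J|\psi|\,dt+\eps_j\ell .
\]

On a fast $s$-arc, let $\kappa=\rho^{1/3}$. Use a smooth cutoff to write $\beta=\beta_1+\beta_2$, where $|\beta_1|\le|\beta|$, $\beta_1$ is supported in $|v|\le2\kappa R$, and $|\beta_2'|\lesssim(\kappa R)^{-2}$. Use \eqref{remez} for $\beta_1$. For $\beta_2$, replace $v$ by $\tilde v$ and integrate by parts. Since $1/R\lesssim\ell/h$, we get
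\[
\Big|\int_J\psi'\beta(v)\,dt\Big|\lesssim(\kappa+\eps_j)^{1/N}\ell+\eps_j\kappa^{-2}\ell+\frac\rho{\kappa^2R}\lesssim\big(h^{-1}\rho^\alpha+o(1)\big)\ell .
\]
Sum over the $s$-arcs and integrate in $g$. With \eqref{tv} and \eqref{fast}, this proves \eqref{eqs}.

\step{Step 3: strong convergence.}
For each $\rho$, take the balls of radius $\rho$ centred at a maximal $\rho/2$-separated set. Let $\mathcal B_\rho$ consist of those that meet $\Omega_{s-2h}$. If $\rho\le h/20$, the balls $8B$ with $B\in\mathcal B_\rho$ lie in $\Omega_{s-h}$, and they split into $O(1)$ disjoint families. Within each family, add nearly extremal test functions with suitable phases, and apply \eqref{eqs} to the sum. For every $\mathcal B\subset\mathcal B_\rho$ we obtain
\begin{equation}\label{sum}
\sum_{B\in\mathcal B}|B|\err(m_j,B)\lesssim h^{-1}\Big(\rho\sum_{B\in\mathcal B}|B|+\rho^\alpha|\Omega_s\cap\{|u_j|>4\}|\Big)+o(1).
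\end{equation}

Take $s=\frac12$ and $h=\frac1{10}$. Corollary \ref{rigid} and H\"older's inequality give
\[
\limsup_j\sum_{B\in\mathcal B_\rho}\int_B|m_j-(m_j)_B|\lesssim\rho^{c_0\alpha}.
\]
As $\rho$ is arbitrary and $|m_j|\le1$, the sequence $m_j$ is precompact in $L^1(\Omega_{1/10})$. Pass to a subsequence that converges almost everywhere on $\Omega_{1/10}$. The limit is $m=(u-i)^{-1}$, where $u$ takes values in $\R\cup\{\infty\}$. For $s\le\frac1{10}$, inequality \eqref{sum} holds for $m$, with the set $\{|u|>3\}$ on the right and without the term $o(1)$.

\step{Step 4: $|u|\le2$ a.e.\ on $\Omega_{1/20}$.}
We first find constants $b,\tau_0>0$ such that, for $s\in[\frac1{20},\frac1{10}]$, $\lambda\in[1,2]$ and $0<\tau\le\tau_0$,
\begin{equation}\label{dg}
|\Omega_s\cap\{|u|>\lambda\}|\le\tau\quad\Longrightarrow\quad|\Omega_{s-\tau^b}\cap\{|u|>\lambda+\tau^b\}|\le\tau^{1+b}.
\end{equation}
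Put $\rho_0=\tau^{1/(2Q)}$ and $h=\rho_0^{\alpha/4}$. For $\rho=2^{-l}\rho_0$, $l\ge0$, call $B\in\mathcal B_\rho$ \emph{bad} if $\err(m,B)>\rho^{\alpha/2}$. Apply \eqref{sum} to the bad balls of radius $\rho$. Since $h^{-1}\le\rho^{-\alpha/4}$, the first term on the right can be absorbed, and these balls have total volume $O(\rho^{\alpha/4}\tau)$. So the bad balls of all radii have total volume $O(\rho_0^{\alpha/4}\tau)$.

Let $p\in\Omega_{s-2h}$ be a Lebesgue point of $m$ that lies in no bad ball. Choose $B^l\in\mathcal B_{2^{-l}\rho_0}$ whose centre is within $2^{-l-1}\rho_0$ of $p$. Consecutive balls overlap in a fixed fraction of their volume. Summing the bounds of Corollary \ref{rigid} gives
\[
\frac1{|B^0|}\int_{B^0}|m-m(p)|\lesssim\rho_0^{c_0\alpha/2}.
\]
Since $|B^0|\approx\tau^{1/2}$, we have $|u|\le\lambda$ on at least half of $B^0$. So $m(p)$ is within $O(\rho_0^{c_0\alpha/2})$ of $(v-i)^{-1}$ for some $|v|\le\lambda$. Hence $|u(p)|\le\lambda+O(\rho_0^{c_0\alpha/2})$. This proves \eqref{dg} for small enough $b$ and $\tau_0$.

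Now we use flatness. Let $|t|\le\frac1{10}$. Every $g$ counted in the definition of flatness has $\pi_tg\in U_t:=e^{tS}\square_{1/2+\eta}$. We have $\square_{1/10}\subset U_t\subset\square_1$ and $|U_t|=(1+2\eta)^k$. If $t\notin W_j$, it follows that $|u_j(t,\cdot)|\le\eta$ on a subset of $U_t$ of measure at least $1-\eta-\eps_j$. Letting $j\to\infty$, we get
\[
|\Omega_{1/10}\cap\{|u|>1\}|\le C\eta .
\]
Iterate \eqref{dg}, starting from $s=\frac1{10}$, $\lambda=1$ and $\tau=C\eta$. If $\eta$ is small, the increments $\tau^b$ sum to less than $\frac1{20}$, and $\tau\to0$. This completes Step 4 and fixes $\eta$.

\step{Step 5: the limit measure.}
Take $s=\frac1{20}$. By Step 4 and \eqref{fast}, the fast $s$-arcs have $F_j$-mass $o(1)$. Let $\nu_j$ be the restriction of $\mu_j$ to those $g$ that have a slow $s$-arc on which $c_g$ meets $\Omega_{1/30}$. Such an $s$-arc has length $\gtrsim1$. So the masses of $\nu_j$ are bounded, and $\|g\|\lesssim1$ by \eqref{poly}.

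For such $g$, every arc on which $c_g$ meets $\Omega_{1/30}$ has length $\gtrsim1$, so it is retained when $j$ is large. Therefore $\nu_j\times dt$ and $F_j$ differ by $o(1)$ in total variation on $\{c_g(t)\in\Omega_{1/30}\}$.

The measure $\nu_j$ is carried by the $O(\eps_j)$-neighbourhood of a fixed bounded set of polynomials of degree less than $N$. So a subsequence converges weakly to a compactly supported measure $\nu$ on these polynomials. By \eqref{tv} and the convergence $u_j\to u$, Lemma \ref{liouville} applies to $\nu$ on $\Omega_{1/30}$. This proves the proposition.
\end{proof}

For $g\in X$ and $r>0$, let $\mu^{g,r}$ be $r^{-k}$ times the image of $\mu$ under $f\mapsto(f-g)/r$. Put $u^{g,r}(t,x)=(u(t,\pi_tg+rx)-g^{(k)}(t))/r$. The defect of $(\mu^{g,r},u^{g,r})$ gives $\square_1$ the mass
\begin{equation}\label{scale}
r^{-k}\Delta_t(\pi_tg+\square_r).
\end{equation}
Fix $\eta$ from Proposition \ref{gap}, and put $\theta=1/(100k)$.

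\begin{corollary}\label{onestep}
There are $\eps\in(0,\frac1{10})$ and $C$ with the following property. If $(\mu,u)$ is an $\eta$-flat $\eps$-tiling and $|a|\le\theta$, then
\[
\mu\{g:\|g\|\le C,\ |\pi_0g-a|\le\theta^2,\ \mu^{g,\theta}\text{ is $\eta$-flat}\}\ge\eps .
\]
\end{corollary}

\begin{proof}
Choose $C$ so that $\|g_*+T_a\|\le C-1$ whenever $g_*$ is as in Proposition \ref{gap} and $|a|\le\theta$. Suppose that there are counterexamples $(\mu_j,u_j,a_j)$ with $\eps_j\to0$ and $a_j\to a$. Apply Proposition \ref{gap}. Choose $0<\delta<\min(\theta^2,\eta\theta)/2$ with $(\theta-2\delta)^k>(1-\eta)\theta^k$. The open set
\[
\mathcal O=\{f:|\pi_0f-a|<\theta/2-\delta,\ \sup|(f-g_*)^{(k)}|<\delta\}
\]
has $\nu(\mathcal O)=(\theta-2\delta)^k$. So $\mu_j(\mathcal O)>(1-\eta)\theta^k$ for large $j$. It follows that every $g$ with $\|g-g_*-T_a\|<\delta$ has the three required properties. This open ball has positive $\nu$-measure, so its $\mu_j$-measure exceeds $\eps_j$ for large $j$. This is a contradiction.
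\end{proof}

\section{Proof of Theorem \ref{general}}

Let $\eps$ be the constant of Corollary \ref{onestep}, and let $\eps'>0$ be much smaller. Constants may now depend on $\eps$ and on the family $(f_z)$, but not on $\eps'$. Assume that the conclusion of (a) fails. We find a Lipschitz image of $\R^k$ with positive $\mu$-measure.

\step{Step 1: a density point.}
Let $\lambda$ be the image of $dt\times\mu$ under $(t,z)\mapsto(t,\Pi_tz)$, and let $\varrho$ be the density of its absolutely continuous part. Disintegrating $dt\times\mu$ over $\lambda$ gives a Borel version $\mu_p$, $p=(t,x)$, of the conditional measures. By assumption, there is a set of $p$ of positive Lebesgue measure on which $\varrho(p)>0$ and $\mu_p$ has an atom.

For each such $p$, the atom carries more than a fraction $1-\eps'$ of the $\mu_p$-mass of some dyadic cube. There are countably many cubes. After restricting $\mu$ to one of them, we may assume that on a set of positive Lebesgue measure, $\varrho(p)>0$ and $\mu_p$ has an atom $z(p)$ of mass greater than $1-\eps'$. Put $U(p)=f_{z(p)}^{(k)}(t)$ on this set and $U=0$ elsewhere. This is a bounded Borel function.

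Let $\lambda'\le\lambda$ be the image of the restriction of $dt\times\mu$ to $\{f_z^{(k)}(t)\ne U(t,\Pi_tz)\}$. On the set just described, the density of $\lambda'$ is at most $\eps'\varrho$. The differentiation theorem holds for Carnot--Carath\'eodory balls. So there is a point $p_0=(t_0,x^0)$, with $t_0$ interior to $I$, such that after multiplying $\mu$ by $1/\varrho(p_0)$,
\begin{equation}\label{leb}
(|\lambda-\Leb|+\lambda')(B(p_0,\sigma))+\int_{B(p_0,\sigma)}|U-U(p_0)|\lesssim\eps'\sigma^Q
\end{equation}
for all small $\sigma$.

\step{Step 2: rescaling.}
Let $q$ be the polynomial of degree at most $k$ with $\pi_{t_0}q=x^0$ and $q^{(k)}=U(p_0)$. For $|s|\le2$, put
\[
g_z(s)=\sigma^{-k}(f_z-q)(t_0+\sigma s),\qquad\Psi(s,x)=(t_0+\sigma s,\ \pi_{t_0+\sigma s}q+D_\sigma x).
\]
Let $\tilde\mu$ be $\sigma^{1-Q}$ times the image of $\mu$ under $z\mapsto g_z$. Let $u=U\circ\Psi-U(p_0)$, and let $\Delta_s$ be the defect of $(\tilde\mu,u)$.

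The family $(f_z)$ is compact in $C^{N-1}(I)$. So the functions $g_z^{(k)}$ are uniformly bounded, and each varies by at most $\eta/4$ if $\sigma$ is small. In particular, there is a constant $C_2$ such that $|\pi_sg_z|<2$ for one $s\in[-2,2]$ implies $|\pi_sg_z|<C_2-1$ for all $s\in[-2,2]$.

The map $\Psi$ has Jacobian $\sigma^Q$, and it sends $(-2,2)\times\square_{C_2}$ into $B(p_0,C\sigma)$. By \eqref{leb},
\[
\int_{-2}^2\Big(\Delta_s(\square_{C_2})+\int_{\square_{C_2}}|u(s,x)|\,dx\Big)ds\lesssim\eps' .
\]
Choose a time in $(-1,1)$ at which the integrand is $O(\eps')$. Translate this time to $0$, and restrict all functions to $[-1,1]$. Then
\begin{equation}\label{start}
\int_{-1}^1\Delta_t(\square_{C_2})\,dt+\Delta_0(\square_{C_2})+\int_{\square_{C_2}}|u(0,x)|\,dx\lesssim\eps' .
\end{equation}
By \eqref{nd}, every difference $g_z-g_{z'}$ is a $C_0\omega(2\sigma)$-polynomial. Fix $\sigma$ so small that all the above holds and $C_0\omega(2\sigma)\le\eps$. For this $\sigma$, the map $z\mapsto g_z$ is bi-Lipschitz from $Z$ into $X$.

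\step{Step 3: most particles are good at all scales.}
Call $g=g_z$ \emph{good} if $|\pi_0g|<2$, $\sup|g^{(k)}|\le\eta/2$, and $(\tilde\mu^{g,r},u^{g,r})$ is an $\eps$-tiling for every $0<r\le1$. We claim that
\begin{equation}\label{notgood}
\tilde\mu\{g:|\pi_0g|<2,\ g\text{ is not good}\}\lesssim\eps' .
\end{equation}
By the last two terms in \eqref{start}, the particles with $|\pi_0g|<2$ and $|g^{(k)}(0)|>\eta/4$ have mass $O(\eps')$. Next, let
\[
O_t=\Big\{x\in\square_{C_2-1}:\sup_{r\le1}r^{-k}\Delta_t(x+\square_r)>\eps\Big\}.
\]
By the weak type maximal inequality in $\R^k$,
\[
\pi_{t\#}\tilde\mu(O_t)\le|O_t|+\Delta_t(\square_{C_2})\lesssim\Delta_t(\square_{C_2}).
\]
By \eqref{start}, Fubini and Chebyshev, the particles with $|\{t:\pi_tg\in O_t\}|>\eps$ have mass $O(\eps')$. In view of \eqref{scale}, this proves \eqref{notgood}.

Let $\Delta^*$ be the sum of $\Delta_0|_{\square_2}$ and the image under $\pi_0$ of the restriction of $\tilde\mu$ to the set in \eqref{notgood}. Its mass is $O(\eps')$. If $\eps'$ is small, the maximal inequality shows that
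\[
A=\{a\in\square_{\theta/2}:\Delta^*(a+\square_r)<\eps r^k\text{ for all }0<r\le1\}
\]
has positive Lebesgue measure.

\step{Step 4: iteration.}
Let $a\in A$ and $r_j=\theta^j$. We construct good particles $g_j=g_j(a)$ such that
\begin{equation}\label{iter}
|\pi_0g_j-a|\le\theta r_j,\qquad\tilde\mu^{g_j,r_j}\text{ is $\eta$-flat},\qquad\|g_{j+1}-g_j\|\le Cr_j .
\end{equation}
By \eqref{start} and \eqref{notgood}, the good particles project under $\pi_0$ to a measure within $O(\eps')$ of $\Leb|_{\square_2}$. So there is a good $g_0$ with $|\pi_0g_0-a|\le\theta$, and $\tilde\mu^{g_0,1}$ is $\eta$-flat.

Given $g_j$, apply Corollary \ref{onestep} to $\tilde\mu^{g_j,r_j}$ and the point $(a-\pi_0g_j)/r_j$. This gives a set of candidates for $g_{j+1}$ with $\tilde\mu$-measure at least $\eps r_j^k$. They all project into $a+\square_{r_j}$. Since $a\in A$, one of them is good. This completes the construction. Put $g_\infty(a)=\lim g_j(a)$.

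\step{Step 5: a Lipschitz image of positive measure.}
Define
\[
\mathcal C_j(a)=\{g_z:|\pi_0(g_z-g_j(a))|<r_j/2,\ \sup|(g_z-g_j(a))^{(k)}|\le\eta r_j\}.
\]
By \eqref{iter}, $\tilde\mu(\mathcal C_j(a))\ge\frac9{10}r_j^k$. By \eqref{poly} and \eqref{iter}, $\mathcal C_j(a)$ lies within distance $O(r_j)$ of $g_\infty(a)$.

Let $a\ne a'$ be points of $A$, and choose $j$ with $\theta^2r_j<|a-a'|\le\theta r_j$. Both $\mathcal C_j(a)$ and $\mathcal C_j(a')$ project into $a+\square_{(1/2+2\theta)r_j}$. The $\pi_{0\#}\tilde\mu$-measure of this cube is at most $((1+4\theta)^k+\eps)r_j^k<\frac95r_j^k$. So the two sets intersect, and
\[
\|g_\infty(a)-g_\infty(a')\|\lesssim r_j\lesssim|a-a'| .
\]
Thus $g_\infty$ extends to a Lipschitz map from $\overline A$ onto a compact set $\Gamma\subset\{g_z:z\in Z\}$.

A maximal $2r_j$-separated subset of $A$ has $\gtrsim|A|r_j^{-k}$ points, and the corresponding sets $\mathcal C_j(a)$ are disjoint. So the $O(r_j)$-neighbourhood of $\Gamma$ has $\tilde\mu$-measure $\gtrsim|A|$. Letting $j\to\infty$ gives $\tilde\mu(\Gamma)>0$. Since $z\mapsto g_z$ is bi-Lipschitz, $\mu$ gives positive measure to a Lipschitz image of $\overline A$, and hence to a Lipschitz image of $\R^k$. This contradiction proves (a).

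\step{Proof of (b).}
The maps $\Pi_t$ are Lipschitz, so they send $\HH^k$-null sets to null sets. We may therefore assume that $E$ is compact and $\HH^k(E)<\infty$. Let $\mu=\HH^k|_E$.

For Borel sets $A\subset\Pi_tE$ we have $|A|\lesssim\mu(\Pi_t^{-1}A)$. So the absolutely continuous part of $\Pi_{t\#}\mu$ has positive density a.e.\ on $\Pi_tE$. Eilenberg's inequality \cite[Theorem 7.7]{M} states that $\int^*\#(E\cap\Pi_t^{-1}(x))\,dx\lesssim\HH^k(E)$. So almost every fibre is finite, and $\mu_{t,x}$ is atomic for Lebesgue almost every $x\in\Pi_tE$. By (a), $|\Pi_tE|=0$ for a.e.\ $t$.\qed

\section{The remaining statements}

\begin{proof}[Proof of Theorem \ref{main}]
The functions $f_z(t)=z\cdot\gamma(t)$ satisfy \eqref{nd} with $N=n$ on every closed ball $Z$. The linear maps $\Pi_t$ and $\pr_t$ have the same kernel. So (a) follows from Theorem \ref{general}(b).

For (b), let $W$ be a $k$-dimensional subspace. The determinant of $\Pi_t|_W$ is the Wronskian of a basis of $\{f_w:w\in W\}$. Given $t_0$, nondegeneracy lets us choose this basis with distinct orders of vanishing $d_1<\dots<d_k\le n-1$ at $t_0$. By Taylor's formula and \eqref{wr}, the Wronskian is $(c+o(1))(t-t_0)^{\sum(d_i-i+1)}$ with $c\ne0$. So its zeros are isolated, and it has finitely many in $I$.

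If $E$ is not purely $k$-unrectifiable, it contains a subset $E'$ of positive measure of a $k$-dimensional $C^1$ submanifold. By the area formula, $|\Pi_tE'|=0$ forces $\Pi_t$ to be singular on the tangent space at almost every point of $E'$. If this happened for an infinite sequence of times, one tangent space would be singular for all of them. We have just seen that this is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
The statement for lines is the case $n=3$, $k=1$. For planes, the statement is local in $t$ and depends only on the kernels of the projections. After a linear change of coordinates and a reparametrization, $\gamma$ is parallel to $(h(s),s,1)$, with $h\in C^2$ and $h''\ne0$.

Put $t=h'(s)$ and $h^*(t)=ts-h(s)$. Then $(h^*)'(t)=s$, so $h^*$ is $C^2$ and $(h^*)''\ne0$. The curve $\gamma^*(t)=(1,-t,h^*(t))$ is therefore nondegenerate. Both $\gamma^*(t)$ and its derivative are orthogonal to $(h(s),s,1)$. Apply Theorem \ref{main} to $\gamma^*$ with $k=2$.
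\end{proof}

\begin{proof}[Proof of Corollary \ref{unions}]
The unions are analytic sets, so Fubini's theorem applies.

(a) Let $f(s)=as^2/2+bs+c$. The line $\ell(a,b,c)$ consists of the points $(f'(s),\,s,\,f(s)-sf'(s)/2)$. So the section of the union at a given $s$ is an invertible linear image of $\Pi_sE$, for $\gamma(s)=(s^2/2,s,1)$ and $k=2$. Apply Theorem \ref{main}.

(b) The points at which the circles have vertical tangents form two Lipschitz images of $E$, which have zero area. The other points are covered by countably many families of graphs
\[
f_{(a,b,r)}(t)=b\pm\sqrt{r^2-(t-a)^2},
\]
with $(a,b,r)$ in a small closed ball and $t$ in a compact interval on which $|t-a|<r$. A point, a slope and a nonzero curvature determine a circle smoothly. So each family satisfies \eqref{nd} with $N=3$. If $E$ is purely $1$-unrectifiable, Theorem \ref{general}(b) with $k=1$ shows that the union has zero area.

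Otherwise, $E$ contains a subset of positive length of a regular $C^1$ curve $(a(s),b(s),r(s))$. The map $(s,\phi)\mapsto(a+r\cos\phi,\,b+r\sin\phi)$ has Jacobian $r(a'\cos\phi+b'\sin\phi+r')$, which is nonzero almost everywhere. By the area formula, the union has positive area.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} E.~Acerbi and N.~Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).
\bibitem{BT} M.~S.~Baouendi and F.~Treves, \emph{A microlocal version of Bochner's tube theorem}, Indiana Univ. Math. J. 31 (1982).
\bibitem{B} A.~S.~Besicovitch, \emph{On the fundamental geometrical properties of linearly measurable plane sets of points III}, Math. Ann. 116 (1939).
\bibitem{BN} H.~Brezis and H.-M.~Nguyen, \emph{The Jacobian determinant revisited}, Invent. Math. 185 (2011).
\bibitem{FO} K.~F\"assler and T.~Orponen, \emph{On restricted families of projections in $\R^3$}, Proc. London Math. Soc. 109 (2014).
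\bibitem{F} H.~Federer, \emph{The $(\varphi,k)$ rectifiable subsets of $n$ space}, Trans. Amer. Math. Soc. 62 (1947).
\bibitem{FS} G.~B.~Folland and E.~M.~Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton Univ. Press, 1982.
\bibitem{G6} S.~Gan, S.~Guo, L.~Guth, T.~L.~J.~Harris, D.~Maldague and H.~Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.
\bibitem{GGW} S.~Gan, S.~Guo and H.~Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. 12 (2024).
\bibitem{GGM} S.~Gan, L.~Guth and D.~Maldague, \emph{An exceptional set estimate for restricted projections to lines in $\R^3$}, J. Geom. Anal. 34 (2024).
\bibitem{HK} P.~Haj\l asz and P.~Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).
\bibitem{H1} T.~L.~J.~Harris, \emph{Length of sets under restricted families of projections onto lines}, arXiv:2208.06896.
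\bibitem{H2} T.~L.~J.~Harris, \emph{An $L^{4/3}$ $SL_2$ Kakeya maximal inequality}, arXiv:2311.14667 (version of November 2023).
\bibitem{HJJL} R.~Hovila, E.~J\"arvenp\"a\"a, M.~J\"arvenp\"a\"a and F.~Ledrappier, \emph{Besicovitch--Federer projection theorem and geodesic flows on Riemann surfaces}, Geom. Dedicata 161 (2012).
\bibitem{JO} S.~Jeon and C.~Oh, \emph{Positive measure for restricted projections along smooth non-degenerate curves}, arXiv:2608.21822.
\bibitem{KOV} A.~K\"aenm\"aki, T.~Orponen and L.~Venieri, \emph{A Marstrand-type restricted projection theorem in $\R^3$}, arXiv:1708.04859.
\bibitem{LMT} I.~\L aba, A.~McDonald and K.~Taylor, \emph{Favard length and generalized projections}, arXiv:2607.28793.
\bibitem{LPT} P.-L.~Lions, B.~Perthame and E.~Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. 7 (1994).
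\bibitem{M} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.
\bibitem{Mu} F.~Murat, \emph{L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$}, J. Math. Pures Appl. 60 (1981).
\bibitem{OAI} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions}, preprint, September 2026, github.com/openai/math.
\bibitem{PYZ} M.~Pramanik, T.~Yang and J.~Zahl, \emph{A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\R^3$}, arXiv:2207.02259.
\bibitem{ST} K.~Simon and K.~Taylor, \emph{Dimension and measure of sums of planar sets and curves}, Mathematika 68 (2022).
\bibitem{T} E.~Tasso, \emph{Besicovitch--Federer projection theorem for measures}, arXiv:2511.12636.
\bibitem{W} T.~Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).
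\end{thebibliography}

\end{document}
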